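\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\f[1]{\mathfrak{#1}}
\newcommand\eps{\varepsilon}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\cD{\mathcal D}
\newcommand\cS{\mathcal S}
\newcommand\proof{{\sl Proof. }}
\newcommand\qed{\hspace*{\fill}$\Box$\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{de}[theo]{Definition}
\newtheorem{co}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\begin{document}
\title{The Auslander conjecture in real rank two\\ and for most Levi factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent We prove that an affine crystallographic group is virtually polycyclic if the Levi factor of its Zariski closure has real rank at most two. We obtain the same conclusion in arbitrary rank if the simple factors avoid a short list and at most one non-compact factor has type $G_2$. There is no restriction on the dimension or on the unipotent radical. The results also hold for NIL-affine crystallographic groups.
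\end{abstract}
\tableofcontents

\section{Introduction}
Euclidean crystallographic groups have been understood since Bieberbach, but the structure of affine ones is still unknown. A subgroup $\Gamma\subset{\rm Aff}(\R^n)$ is called crystallographic if it acts properly discontinuously and cocompactly. The Auslander conjecture \cite{Au} predicts that such a group is virtually polycyclic. Tomanov \cite{To} extended the question to spaces $\mathbf G/\mathbf H$, where $\mathbf G$ is a real linear algebraic group and $\mathbf H$ is an algebraic subgroup containing a maximal reductive subgroup. This includes NIL-affine actions on nilpotent Lie groups \cite{BDD,DP}. By the Levi factor of $\Gamma$ we mean a Levi subalgebra of the Lie algebra of its Zariski closure. The conjecture says that it is zero.

The affine conjecture was proved for $n\le3$ by Fried and Goldman \cite{FG}, for $n\le5$ by Tomanov \cite{To} and for $n\le6$ by Abels, Margulis and Soifer \cite{AMS5}. Results in arbitrary dimension have mostly been confined to real rank one. Goldman and Kamishima \cite{GK} treated Lorentzian linear parts, and Grunewald and Margulis \cite{GM} linear parts in a group of real rank one. Soifer \cite{So} and Tomanov (see \cite{To}) allowed products of such groups. In higher rank, the case of an invariant form of signature $(n-2,2)$ is known \cite{AMS3}, and there are obstructions to proper actions with certain Zariski dense semisimple linear parts \cite{AMS2,AMS4,Sm1}. At the end of \cite{AMS5}, the extension to simple factors of real rank two is posed as a conjecture. The authors announce, without proof, that it can be reduced to a question on $G_2$ in dimension seven.

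Kath and Lyko \cite{KL} exclude compact quotients of symmetric spaces whose transvection group is locally $\R^3\rtimes{\rm SO}_0(1,2)$. They separate a discrete group into its translations and its semisimple projection, and examine the closure of the projection. If the closure is large, they build elements whose displacement cancels. In the remaining cases the group is too small to act cocompactly. Our proof has a similar outline, for an arbitrary Levi factor and an arbitrary radical. It requires us
\begin{itemize}
\item[\bf(1)] to find a condition on a simple factor under which displacements can be cancelled,
\item[\bf(2)] to carry out the cancellation for a non-abelian unipotent radical, in the presence of further factors with dense projection,
\item[\bf(3)] to show that the remaining factors leave no room for a compact quotient.
\end{itemize}

\paragraph*{(1) Reversible modules} We call a module of a simple Lie algebra reversible if it satisfies two conditions on the longest element of the restricted Weyl group, see Definition~\ref{Drev}. The first one is the negation of Smilga's criterion for the existence of proper affine actions \cite{Sm2}. It turns out that a module whose dimension does not exceed that of the Riemannian symmetric space is almost always reversible. Apart from type $G_2$, exceptions can occur only for
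\begin{equation}\label{list}
\begin{array}{l}
\f{sl}(m,\R),\ \f{sl}(m,\C)\ \ (m\ge4),\qquad \f{sl}(m,\HH)\ \ (m\ge5\text{ odd}),\qquad \f e_{6(6)},\ \f e_6(\C),\\[0.5ex]
\f{so}(m,m),\ \f{so}(m+1,m),\ \f{so}(2m,\C),\ \f{so}(2m+1,\C)\ \ (m\ge3\text{ odd}).
\end{array}
\end{equation}

\paragraph*{(2) Proper actions} Our main tool is Theorem~\ref{Temb}. It says that a properly acting group which embeds discretely into its semisimple quotient still embeds discretely after all reversible factors have been discarded. The proof descends from Margulis's lemma on opposite signs \cite{Ma1,AMS2}. Here the displacement lies in a nilpotent group, so it does not cancel when we multiply by an inverse. We instead choose the letters of a long word one after another and steer the displacement into a compact set.

\paragraph*{(3) Compact quotients} Theorem~\ref{Temb} bounds the cohomological dimension of a crystallographic group. This leads to our main result.

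\begin{theo}\label{Tmain}
Let $\mathbf G$ be a real linear algebraic group and $\mathbf H$ an algebraic subgroup containing a maximal reductive subgroup. Let $\Gamma\subset\mathbf G$ act properly discontinuously and cocompactly on $\mathbf G/\mathbf H$. Suppose that the Levi factor of $\Gamma$ has no simple ideal from {\rm(\ref{list})} and at most one non-compact simple ideal of type $G_2$. Then $\Gamma$ is virtually polycyclic.
\end{theo}

The theorem covers, for instance, arbitrary sums of the algebras $\f{su}(p,q)$, $\f{sp}(p,q)$, $\f{so}^*(2m)$, $\f{so}(p,q)$ with $|p-q|\ge2$, real and complex symplectic algebras, and all algebras of type $F_4$, $E_7$ or $E_8$. Every algebra in (\ref{list}) has real rank at least three, so the case of rank two is settled completely.

\begin{co}
An affine or NIL-affine crystallographic group whose Levi factor has real rank at most two is virtually polycyclic. In particular, the Auslander conjecture holds if the linear part lies in a reductive algebraic group of semisimple real rank at most two, acting in any representation.
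\end{co}

For example, closed complete flat manifolds with holonomy in ${\rm U}(p,2)$ or ${\rm Sp}(p,2)$ have virtually polycyclic fundamental group. We do not prove the full Auslander conjecture. The factors (\ref{list}) are not treated here, nor is the case of several non-compact factors of type $G_2$. The latter is the only case of the conjecture from \cite{AMS5} that we leave out.

\section{Reversible modules}\label{S2}
From now on, $G$ is the identity component, in the Lie topology, of a real linear algebraic group. We write $G=U\rtimes R$, where $U$ is unipotent and $R$ is reductive. A \emph{model} is a space $Y=G/(U'\rtimes R)$, where $U'\subset U$ is a connected $R$-invariant subgroup. Its base point is denoted by $o$. Every reductive subgroup of $G$ is conjugate into $R$, so it has a fixed point in $Y$.

Let $\f u^k$ be the lower central series of $\f u$. Choose $R$-invariant complements $V_k$ of $\f u^{k+1}+(\f u^k\cap\f u')$ in $\f u^k$, and put $V=\bigoplus V_k\cong\f u/\f u'$. The map $(v_1,v_2,\dots)\mapsto\exp v_1\exp v_2\cdots o$ identifies $V$ with $Y$. In these coordinates $R$ acts linearly and the action $U\times Y\to Y$ is polynomial.

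Let $\f s$ be a non-compact simple real Lie algebra with Riemannian symmetric space $X$. Let $\f a$ be a Cartan subspace, $\f l$ its centraliser and $w$ the longest element of the restricted Weyl group. For every $\f s$-module $W$, the element $w$ acts on the space $W^{\f l}$ of $\f l$-invariants.

\begin{de}\label{Drev}
A real $\f s$-module $W$ is called reversible if
\begin{itemize}
\item[\rm(R1)] $w$ acts trivially on $W^{\f l}$,
\item[\rm(R2)] the non-zero weights of $\f a$ on $W$ that are fixed by $w$ lie in an open half-space.
\end{itemize}
\end{de}
This property depends only on the isomorphism types of the non-trivial irreducible summands, and it passes to submodules.

\begin{lm}\label{Lsmall}
Suppose that $\f s$ is not in {\rm(\ref{list})}. Let $W$ be a module without trivial summands such that $\dim W\le\dim X$. Then $W$ is reversible, unless $(\f s,\dim W,\dim X)$ equals $(\f g_{2(2)},7,8)$ or $(\f g_2(\C),14,14)$.
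\end{lm}
\proof ad (R1). We may assume that $W$ is irreducible and $W^{\f l}\ne0$. Let $\f k=\f s$ if $\f s$ is complex, and $\f k=\f s_\C$ otherwise. In the first case $W_\C$ is not a tensor product of two non-trivial $\f k$-modules, since such a product has dimension greater than $\dim_\C\f k=\dim X$. So in both cases $W$ comes from a non-trivial irreducible $\f k$-module $F$ that has a zero weight and satisfies
\[\dim F\le\tfrac12|\Phi|+{\rm rank}\,\f k,\]
where $\Phi$ is the root system of $\f k$. All short roots are weights of $F$. By the inequality, not all roots are weights, so $\Phi$ is not simply laced. Type $C_m$ with $m\ge3$ is impossible since $2m(m-1)+1>m^2+m$. In type $B_m$, every dominant element of the root lattice other than $0$ and $e_1$ dominates the highest root. Hence $F$ is the standard module of $B_m$, the $26$-dimensional module of $F_4$ or the $7$-dimensional module of $G_2$.

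The last module gives the two exceptions. For the standard module of $\f{so}(p,q)$ with $p\ge q+3$ we have $W^{\f l}=0$. For split or complex $B_m$, the element $w$ acts on the zero weight space by $(-1)^m$, and $m$ is even by assumption. In type $F_4$ the algebra is split or complex, because $\dim X=16$ for $\f f_{4(-20)}$. Then $w=-1$ lies in the Weyl group of the long root subalgebra $D_4$, which acts trivially on the zero weight space.

ad (R2). There is nothing to show if $w=-1$. The other algebras outside (\ref{list}) are the following. For $\f{sl}(3,\mathbb K)$ with $\mathbb K=\R,\C,\HH$, we have $\dim X=5,8,14$. Thus a non-zero $W$ is $\mathbb K^3$ or its dual, and exactly one weight is fixed by $w$. For $\f{sl}(m,\HH)$ with $m$ even, we have $\dim X=m(2m-1)-1$. Thus $W$ is a sum of copies of $\HH^m$ and its dual, and no weight is fixed. For $\f e_{6(-26)}$ we have $\dim X=26$, so $W=0$. \qed

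Now let $V$ be a module of a sum $\bigoplus\f s_i$ of non-compact simple algebras, and decompose it into irreducible summands. Each summand $W$ restricts to a multiple of an irreducible $\f s_i$-module $W_i$. Let $d_i$ be the sum of $\dim W_i$ over all summands for which $W_i$ is non-trivial.

\begin{lm}\label{Lshare}
We have $\sum d_i\le\dim V$.
\end{lm}
\proof We may assume that $V=W$ is irreducible and that there are at least two factors, all acting non-trivially. Let $\bigotimes F_i$ be an irreducible summand of $W_\C$ and put $f_i=\dim F_i\ge2$. Then $\dim W_i=f_i$ if $F_i$ has real type, and $\dim W_i=2f_i$ otherwise. If all $F_i$ have real type, or if their product does not, the claim follows from $\prod f_i\ge\sum f_i$. Otherwise at least two of the $F_i$ are quaternionic. These satisfy $f_i\ge4$ since $\f s_i$ is not compact, and therefore $\prod f_i\ge2\sum f_i$. \qed

\section{Products of contracting elements}\label{S3}
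In this section $G=U\rtimes S$, where $S=S_DS'$ is an almost direct product of connected semisimple groups. The factor $S_D$ may be trivial. We fix a Zariski dense subgroup $\Lambda\subset G$ whose image in $S/S'$ is dense in the Lie topology. Let $\f a$ be a Cartan subspace of $\f s'$ with closed Weyl chamber $\f a^+$, and let $MA$ be its centraliser in $S'$. The Cartan projection of the $S'$-component is denoted by $\mu$. We represent the longest Weyl element $w$ by $\dot w\in S'$.

\subsection{Preparatory calculations}
An element $a_0\in\f a^+$ splits $\f g=\f n^-\oplus\f z\oplus\f n^+$ according to the sign of the eigenvalues of ${\rm ad}\,a_0$. Let $Z$ be the centraliser of $a_0$ in $G$. The big cell $\Omega=N^-ZN^+$ is Zariski open. We will always assume that $U$ is trivial or that $a_0$ is \emph{generic}, which means that no non-zero weight of $\f a$ on $\f g$ vanishes on $a_0$. Then
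\[Z=A_0\times(U_0\rtimes Q),\qquad Q=S_DM_0,\]
where $U_0=U\cap Z$ and $M_0A_0$ is the Langlands decomposition of $Z\cap S'$. For generic $a_0$ we have $M_0=M$ and $A_0=A$. We write $x\in\Omega$ as
\[x=n^-(x)\,z(x)\,n^+(x),\qquad z(x)=e^{a(x)}u(x)q(x).\]
If $x,y\in\Omega$ and $n^+(x)n^-(y)=m^-e\,m^+\in\Omega$, then $xy\in\Omega$ has the decomposition
\begin{equation}\label{prod}
xy=\big(n^-(x)\,z(x)m^-z(x)^{-1}\big)\cdot\big(z(x)\,e\,z(y)\big)\cdot\big(z(y)^{-1}m^+z(y)\,n^+(y)\big).
\end{equation}

Let $|x|$ be the distance from $x$ to $1$ in a left-invariant Riemannian metric. Denote by $\Omega_\eps$ the set of $x\in\Omega$ for which $|n^\pm(x)|$, $\|\Ad z(x)|_{\f n^-}\|$ and $\|\Ad z(x)^{-1}|_{\f n^+}\|$ are at most $\eps$. A sequence $g_j$ is \emph{contracting} if $g_j\in\Omega_{\eps_j}$ with $\eps_j\to0$. It is \emph{admissible} if, in addition, $g_j\in\Lambda$ and $q(g_j)$ is bounded.

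\begin{lm}\label{Lprod}
\begin{enumerate}[label=(\roman*)]
\item Let $g_j,g_j'$ be contracting and $c_j\to c\in\Omega$. Then $g_jc_jg_j'$ is contracting for large $j$, and its $Z$-component is $z(g_j)e_jz(g_j')$ with $e_j\to z(c)$.
\item Suppose that $c_jg_jc_j'\in\Lambda$, where $g_j$ is contracting and $c_j$, $c_j'$, $q(g_j)$ are bounded. Then a conjugate of $\Lambda$ contains an admissible sequence.
\item There is a constant $C$ with the following property for all small $\eps$. Let $n\in N^+$ with $|n|\le2\eps$, let $g_i\in\Omega_\eps$, and put $x_k=ng_1\cdots g_k$. Then $x_k\in\Omega$ and
\[|n^+(x_k)|\le2\eps,\quad |n^-(x_k)|\le C\eps,\quad z(x_k)=z(x_{k-1})\,e_k\,z(g_k),\quad |e_k|\le C\eps.\]
\item If $n=1$ in (iii), there are $c_0,\dots,c_k$ with $|c_i|=O(\eps)$ such that $c_0=n^-(x_k)$ and $c_{i-1}^{-1}g_ic_i=e_iz(g_i)$.
\end{enumerate}
\end{lm}
\proof By (\ref{prod}), the outer components of $c_jg_j'$ tend to $n^-(c)$ and $1$, and $z(c_jg_j')z(g_j')^{-1}\to z(c)$. There is a similar statement for right multiplication. A second application of (\ref{prod}) gives (i).

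For (ii), assume $c_j\to c$ and $c_j'\to c'$. Choose $f\in\Lambda$ with $c'fc=n^-zn^+\in\Omega$ and put $x=c(n^+)^{-1}$. Then $x^{-1}c_j\to n^+$ and $c_j'fx\to n^-z$. By the first paragraph, $x^{-1}c_jg_jc_j'fx$ is contracting with bounded $q$.

Part (iii) follows from (\ref{prod}) by induction. In each step $m^\pm$ and $e$ have size $O(\eps)$. So the new $N^+$-component has size at most $\eps+O(\eps^2)$. Since $\Ad z(x_k)$ has norm at most $(2\eps)^k$ on $\f n^-$, the changes of the $N^-$-component add up to $O(\eps)$.

For (iv), put $c_i=x_i^{-1}n^-(x_k)z(x_i)$. This equals $n^+(x_i)^{-1}\,n^-\big(n^+(x_i)g_{i+1}\cdots g_k\big)$, which is small by (iii). \qed

The next lemma lifts (iv) from $S$ to $G$. We put $\f u^\pm=\f u\cap\f n^\pm$.

\begin{lm}\label{Ldiag}
Let $a_0$ be generic. Let $y_1,\dots,y_k$ lie in a fixed compact set, with $y_i\in Ul_i$ and $l_i\in Z\cap S$. Suppose that $l_i\cdots l_j$ on $\f u^-$, and its inverse on $\f u^+$, have norm at most $C\tau^{j-i}$ for all $i\le j$, where $\tau<1$. Then $y_1\cdots y_k=c\,z_1\cdots z_k\,c'$, where $z_i\in U_0l_i$ and where $c,c',z_i$ are bounded independently of $k$.
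\end{lm}
\proof Suppose that $y_i=\exp(\xi_i)z_i$ with bounded $\xi_i\in\f u^m$ and $z_i\in U_0l_i$. This holds for $m=1$. Define $\eta_i^\pm\in\f u^m\cap\f u^\pm$ by
\[\eta_{i-1}^\pm=\xi_i^\pm+l_i\eta_i^\pm,\qquad \eta_k^-=0,\qquad \eta_0^+=0.\]
By the hypothesis, $\eta_i=\eta_i^++\eta_i^-$ is bounded. The elements $\exp(-\eta_{i-1})y_i\exp(\eta_i)$ have the same form with $m+1$ in place of $m$. The claim follows by induction. \qed

\subsection{Admissible sequences}
Suppose that an admissible sequence exists. Let $\Sigma\subset Q$ be the set of limits of $q(g_j)$ over all admissible sequences. By Lemma~\ref{Lprod}\,(i) and a diagonal argument, $\Sigma$ is a closed semigroup, and
\begin{equation}\label{sand}
\sigma\,q(\Lambda\cap\Omega)\,\sigma\subset\Sigma\qquad\text{for all }\sigma\in\Sigma.
\end{equation}
We will use twice that a closed subsemigroup of a Lie group is a group if a homomorphism maps it properly onto a group. Indeed, the fibre over $1$ is a compact semigroup, hence a group, and every element can be multiplied into this fibre.

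\begin{lm}\label{Lframe}
If $\Sigma\to S/S'$ is proper, then $M_0$ is compact and $\Sigma$ is a group containing the identity component $Q^\circ$. This applies in particular if $a_0$ is generic.
\end{lm}
\proof For a neighbourhood $O$ of $1$ in $S/S'$, let $\Lambda_O$ be its preimage in $\Lambda$. As $O$ shrinks, the Zariski closures of the $\Lambda_O$ stabilise at a subgroup. Each $\Lambda_O$ generates $\Lambda$ because $S/S'$ is connected. So all $\Lambda_O$ are Zariski dense, and $\Lambda\cap\Omega$ has dense image in $S/S'$.

By (\ref{sand}), $\Sigma$ maps onto $S/S'$, so it is a group. Also by (\ref{sand}), $\Sigma A_0$ is Zariski dense in $QA_0$. Hence the Lie algebra of $\Sigma$ is an ideal, and it contains $\f s_D$. Thus $\Sigma$ is the product of $S_D$ and a compact subgroup of $M_0$. Since compact groups are algebraic, Zariski density now shows that $\Sigma$ is open in $Q$. \qed

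The following argument adapts the one of Goldsheid and Margulis \cite{GoM}.

\begin{lm}\label{LexS}
Let $U$ be trivial and $a_0$ generic. Then a conjugate of $\Lambda$ contains an admissible sequence.
\end{lm}
\proof Choose a sequence $\gamma_j\in\Lambda$ with bounded image in $S/S'$ for which the set $\Theta$ of simple roots $\alpha$ with $\alpha(\mu(\gamma_j))\to\infty$ is maximal. The other simple roots are then bounded on $\mu(\gamma_j)$. Replace $a_0$ by an element of $\f a^+$ on which exactly the simple roots in $\Theta$ are positive. By the Cartan decomposition and Lemma~\ref{Lprod}\,(ii), we may assume that an admissible sequence exists for this element.

Suppose that $q_k\in\Sigma$ leaves every compact set but has bounded image in $S/S'$. Choose $g_k\in\Lambda\cap\Omega_{\eps_k}$ with $q(g_k)$ close to $q_k$. If $\eps_k\to0$ fast enough, then $\mu(g_k)$ is, up to a bounded error, the sum of $a(g_k)$ and the Cartan projection of the $M_0$-component of $q_k$. This contradicts the maximality of $\Theta$. So Lemma~\ref{Lframe} applies and $M_0$ is compact. Therefore $\Theta$ contains all simple roots. \qed

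Now let $a_0$ be generic and assume that an admissible sequence exists. We consider two cases at once. In the first case, $U$ is trivial, $E=\f a$ and $v(x)=a(x)$. In the second case, $E=\f u_0/[\f u_0,\f u_0]$ and $v(x)$ is the class of $\log u(x)$. In both cases, $(v,q)$ is a homomorphism from $Z$ to $E\rtimes Q$.

By Lemma~\ref{Lframe}, for each small $\eps$ there is a finite set $F_\eps\subset\Lambda\cap\Omega_\eps$ such that $q(F_\eps)$ is $\eps$-dense in a fixed neighbourhood of $1\in Q$. Let $n\in N^+$ with $|n|\le2\eps$, and let $g_1,g_2,\ldots\in\Lambda\cap\Omega_\eps$ with $|q(g_i)|\le\eps$. We define the \emph{corrected products}
\[x_k=n\,g_1f_1\cdots g_kf_k\]
by choosing $f_k\in F_\eps$ with $q(f_k)$ within $\eps$ of $q(x_{k-1}g_k)^{-1}$. Lemma~\ref{Lprod}\,(iii) gives
\begin{equation}\label{corr}
|q(x_k)|\le C\eps,\qquad \|v(x_k)-v(x_{k-1})-v(g_k)\|\le C\eps\|v(g_k)\|+C_\eps,
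\end{equation}
where $C$ is independent of all choices and $C_\eps$ depends only on $F_\eps$. The same estimate holds in every quotient module of $E$.

Let $\cD$ be the cone of all non-zero limits of $t_jv(g_j)$, where $g_j$ is admissible and $t_j\searrow0$. We may multiply $g_j$ on either side by an admissible sequence that grows much more slowly. Left multiplication shows that $\cD$ is $Q^\circ$-invariant. Right multiplication shows that we may always assume $q(g_j)\to1$. Consequently, for $\eta\in\cD$ and small $\eps$ there is a letter $g$ whose increment in (\ref{corr}) is a positive multiple of $\eta+O(\eps)$.

\begin{lm}\label{Lspan}
The cone $\cD$ spans $E$. In the first case it is invariant under $-w$.
\end{lm}
\proof Assume that $\cD$ lies in the kernel of a map $\pi$ of $Q$-modules from $E$ onto $W\ne0$.

Suppose first that $\pi v$ is unbounded on some admissible sequence. We may assume that $q\to1$ along it. Fix a small $\eps$ and take a term $g$ for which $\|\pi v(g)\|$ is much larger than $C_\eps$. The corrected products of $g,g,\dots$ satisfy $\|v(x_k)\|=O(k)$ and $\|\pi v(x_k)\|\ge k$. Let $b_j$ be admissible. For a suitable rapidly increasing $k_j$, the sequence $b_jx_{k_j}b_j$ is admissible and yields an element of $\cD$ outside $\ker\pi$. This is a contradiction.

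So $\pi v$ is bounded on every admissible sequence. The limits of $(\pi v,q)$ then form a closed semigroup $\Sigma_W\subset W\rtimes Q$ that maps properly onto $\Sigma$. Hence it is a group. The kernel is a compact subgroup of $W$, so $\Sigma_W\cong\Sigma$. As a product of a semisimple and a compact group, $\Sigma_W$ fixes a point of the affine space $W$. The analogue of (\ref{sand}) shows that $z(\Lambda\cap\Omega)$ fixes this point as well.

In the second case this contradicts Zariski density. In the first case it means that $\pi a=0$ on $\Lambda\cap\Omega$. Let $\gamma\in\Lambda$ have loxodromic $S'$-component with Jordan projection $\lambda(\gamma)$. For suitable $f,f'\in\Lambda$, formula (\ref{prod}) gives $a(f\gamma^jf')=j\lambda(\gamma)+O(1)$. Thus $\pi\lambda(\gamma)=0$, which contradicts Proposition~\ref{Pquoted}\,(a).

Finally, let $g_j$ be admissible in the first case. Then $\dot wg_j^{-1}\dot w^{-1}$ is contracting with $\f a$-component $-wa(g_j)$. Choose $f,f'\in\Lambda$ with $f\dot w^{-1},\dot wf'\in\Omega$. For a slowly growing admissible $b_j$, the sequence $b_jfg_j^{-1}f'b_j$ is admissible. This proves $-w\cD=\cD$. \qed

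\begin{lm}\label{LexG}
Let $V$ be an $S$-module that is reversible for every non-compact simple factor of $S'$. Then there is a generic $a_0$ for which a conjugate of $\Lambda\subset G$ contains an admissible sequence, and such that all weights $\lambda$ of $\f a$ on $V$ satisfy
\begin{equation}\label{sign}
\lambda(a_0)<0\ \Longrightarrow\ \lambda(wa_0)>0.
\end{equation}
\end{lm}
\proof Apply Lemmas~\ref{LexS} and \ref{Lspan} to the image of $\Lambda$ in $S$. The convex hull of $\cD\subset\f a$ has an interior point $a_1$ with $wa_1=-a_1$. We may assume that only $w$-fixed weights of $V$ vanish on $a_1$. Such a weight is a sum of $w$-fixed weights of the simple factors. By (R2), there is an $a_2$ on which all non-zero $w$-fixed weights are positive. Let $a_0$ be generic and close to $a_1+ta_2$ for a small $t>0$. Then (\ref{sign}) holds, and $a_0$ is a sum of elements of $\cD$.

Fix a small $\eps$. By (\ref{corr}), there is a finite block of letters in the image of $\Lambda$ such that appending it, with corrections, increases $a$ by a positive multiple of $a_0+O(\eps)$. Repeat this block $k$ times and lift the letters to $\Lambda$. Lemma~\ref{Lprod}\,(iv) in $S$ and Lemma~\ref{Ldiag} write the resulting element as $c\,z_1\cdots z_k\,c'$ with bounded $c,c',z_i$. All $q(z_1\cdots z_i)$ are bounded, so $u(z_1\cdots z_k)$ grows polynomially in $k$. The $A$-component contracts exponentially. Hence $z_1\cdots z_k$ is contracting, and Lemma~\ref{Lprod}\,(ii) applies. \qed

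\subsection{Steering the displacement}
Assume that $a_0$ is generic, that an admissible sequence exists and that $U_0\ne1$. We identify $U_0$ with $\f u_0$. Split its lower central series as $\f u_0=E_1\oplus\dots\oplus E_s$, invariantly under $Q$ and $\dot w$. Then $\cD$ spans $E_1\cong\f u_0/[\f u_0,\f u_0]$. Let $\delta_r$ multiply $E_k$ by $r^k$. As $r\to\infty$, the polynomial group laws $\delta_{1/r}(\delta_rx\cdot\delta_ry)$ converge coefficientwise to the graded law $x*y$. Let $\cS$ be the $*$-semigroup generated by $\cD$.

Elements of $\cS$ can be approximated by words. Let $\eta=\eta_1*\dots*\eta_m$ with $\eta_i\in\cD$, and fix a small $\eps$. Choose letters $g_i$ whose increments in (\ref{corr}) are $t_i(\eta_i+O(\eps))$. To any corrected product $x$, append $\lfloor r/t_1\rfloor$ copies of $g_1$, then $\lfloor r/t_2\rfloor$ copies of $g_2$, and so on, always with corrections. The result $x'$ satisfies
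\begin{equation}\label{euler}
\delta_{1/r}\big(u(x)^{-1}u(x')\big)=\eta+O(\eps)+o(1)\qquad(r\to\infty),
\end{equation}
uniformly in $x$. Indeed, $u(x)^{-1}u(x')$ is a product of $O(r)$ elements of a compact set. After rescaling, each of them equals its $E_1$-component divided by $r$, up to $O(r^{-2})$. So the product is an Euler approximation to the horizontal path from $0$ to $\eta$, with velocity perturbed by $O(\eps)$.

\begin{pr}\label{Psteer}
There are an $M$-fixed element $\xi\in\cS$, a closed ball $O$ centred at $-\xi$, a number $\eps>0$ and a compact set $K\subset U_0\rtimes Q$ with the following property. If $r\ge1$, $u\in\delta_rO$ and $n\in N^+$ with $|n|\le2\eps$, then there is a product $g$ of elements of $\Lambda\cap\Omega_\eps$ such that $u\,z(ng)\in AK$.
\end{pr}
\proof By Proposition~\ref{Pquoted}\,(b), $\cS$ has non-empty interior. This interior is a semigroup, and it is invariant under dilations and under $M^\circ$. We find a fixed point in it by an averaging argument from control theory \cite{Su}. Let $\xi$ be an interior point whose components $\xi_1,\dots,\xi_{k-1}$ are $M^\circ$-fixed. The average of $\xi_k$ over $M^\circ$ is a finite convex combination $\sum c_jm_j\xi_k$ with $c_j>0$. The $*$-product of the elements $\delta_{c_j^{1/k}}m_j\xi$ is an interior point whose first $k$ components are fixed. By induction we obtain an $M^\circ$-fixed interior point $\xi$. It is $M$-fixed because $M^\circ A$ is Zariski dense in $MA$.

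If $O$ and $\tau\in(0,1)$ are small enough, then $(-x)*\delta_\tau(-\xi)\in\cS$ for all $x\in O$. Thus every $x\in O$ can be moved to $\delta_\tau(-\xi)$ by an element of $\cS$. By compactness, finitely many elements of $\cS$ suffice to move every $x\in O$ into a fixed compact subset of the interior of $\delta_\tau O$.

By (\ref{euler}), there are now $\eps$ and $r_0$ with the following property. If $r\ge r_0$ and $x$ is a corrected product with $u\cdot u(x)\in\delta_rO$, then $x$ extends to a corrected product $x'$ with $u\cdot u(x')\in\delta_{\tau r}O$. We start with $x=n$ and repeat this until $r<r_0$. \qed

\section{Proper actions}
\begin{pr}\label{Pnp}
Let $G=U\rtimes S_DS'$ and $\Lambda$ be as in Section~\ref{S3}, and let $Y\cong V$ be a model. Suppose that $S'$ is not compact and that $V$ is reversible for each of its non-compact simple factors. Then $\Lambda$ does not act properly discontinuously on $Y$.
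\end{pr}
\proof Choose $a_0$ as in Lemma~\ref{LexG} and conjugate $\Lambda$ accordingly. Let $V^\pm$ be the sum of the weight spaces with $\pm\lambda(a_0)>0$. Then $N^-o=V^-$, since $V^-\subset N^-o$ by our choice of coordinates and $e^{ta_0}$ contracts $N^-o$ to $o$. Condition (\ref{sign}) says that $\dot w^{-1}V^-\subset V^+$.

If $U_0=1$, then $Z$ fixes $o$. An admissible sequence $g_j$ maps $n^+(g_j)^{-1}o$ to $n^-(g_j)o$, and the claim follows. So let $U_0\ne1$, and take $\xi,O,\eps,K$ from Proposition~\ref{Psteer}. We will construct elements $h^{-1}fg\in\Lambda$ depending on a large parameter $r$.

Step 1: The choice of $f$ and $h$.

Choose $f\in\Lambda$ with $\dot wf\in\Omega$, and multiply it on the right by a term of a suitable admissible sequence. By (\ref{prod}) and Lemma~\ref{Lframe}, we can achieve that $|n^+(\dot wf)|<\eps$ and that $q(\dot wf)$ is as close to $M$ as we like. In particular, we may assume that $-q(\dot wf)^{-1}\xi$ is an interior point of $O$.

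Fix a sufficiently small $\eps'>0$. Applying (\ref{euler}) to $\xi$, with $\eps'$ in place of $\eps$, we obtain elements
\[h=n^-u_h\,l\,n^+\in\Lambda,\qquad |n^\pm|=O(\eps'),\qquad \delta_{1/r}u_h=\xi+O(\eps')+o(1),\]
where $u_h\in U_0$ and $l\in QA$. The number of letters of $h$ is proportional to $r$. Hence $l^{-1}$ contracts $V^+$ exponentially in $r$. Write
\[\dot w(n^-)^{-1}f=m^-u_1l_1m^+,\qquad m^\pm\in N^\pm,\quad u_1\in U_0,\quad l_1\in QA.\]
These components are close to those of $\dot wf$. In particular, they are bounded and $|m^+|\le2\eps$.

Step 2: The choice of $g$.

The point $(\delta_r\xi)o$ is fixed by $MA$. By (R1) it is also fixed by $\dot w$. Therefore
\[s=\dot w(\delta_r\xi)^{-1}\dot w^{-1}\cdot\delta_r\xi\ \in U_0\]
fixes $o$. Put $u_2=\dot wu_h\dot w^{-1}s$ and $u=l_1^{-1}u_2^{-1}u_1l_1$. Then $\delta_{1/r}u_2=\xi+O(\eps')+o(1)$, so $u\in\delta_rO$ for large $r$. Proposition~\ref{Psteer} gives an element $g\in\Lambda$ with
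\[m^+g=n_1^-\,u^{-1}e^ak\,n_1^+,\qquad a\in\f a,\quad k\in K,\]
where $n_1^\pm\in N^\pm$ are bounded.

Step 3: The element $h^{-1}fg$ maps a bounded point to a bounded point.

The point $y=(n_1^+)^{-1}k^{-1}o$ is bounded, and $m^+gy=n_1^-u^{-1}o$. Since $u_1l_1u^{-1}=u_2l_1$ and $Z$ normalises $N^-$, we obtain
\[y':=u_h^{-1}(n^-)^{-1}fg\,y=u_h^{-1}\dot w^{-1}m^-u_1l_1n_1^-u^{-1}o\ \in\ u_h^{-1}\dot w^{-1}u_2N^-o.\]
The last set equals $\dot w^{-1}sN^-o=\dot w^{-1}V^-$, so $y'\in V^+$. The formula also shows that $y'$ grows at most polynomially in $r$. Hence $h^{-1}fg\,y=(n^+)^{-1}l^{-1}y'$ is bounded.

Step 4: Infinitely many of the elements $h^{-1}fg$ are distinct.

Otherwise $h^{-1}fg=\gamma$ is constant along a sequence $r\to\infty$, on which we may assume that $n^+$ converges. Then
\[\dot w\,u_hl\,n^+\gamma=m^-u_1l_1\,m^+g.\]
Let $G$ act on the flag manifold of $S'$, and let $\zeta_0$ be the flag fixed by $ZN^+$. The orbit $N^-\zeta_0$ is open and dense. Choose a flag $\zeta$ near $\zeta_0$ with $(\lim n^+)\gamma\zeta\in N^-\zeta_0$. The images of $\zeta$ under the left-hand side tend to $\dot w\zeta_0$. By (\ref{prod}) and Lemma~\ref{Lprod}\,(iii), its images under the right-hand side stay in a compact subset of $N^-\zeta_0$. But $\dot w\zeta_0\notin N^-\zeta_0$ since $S'$ is not compact.

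Steps 3 and 4 show that the action is not proper. \qed

Now let $G$ be arbitrary. Let $\f s_i$ be the non-compact simple ideals of a Levi subalgebra of $R$, and let $S_i$ be their adjoint groups. For a set $I$ of indices, we denote by $p_I$ the projection of $G$ to $S_I=\prod_{i\in I}S_i$. We write $p$ if $I$ consists of all indices.

\begin{theo}\label{Temb}
Let $\Lambda\subset G$ be torsion-free and Zariski dense, and let it act properly discontinuously on a model $Y\cong V$. Suppose that $p|_\Lambda$ is injective with discrete image. Let $T$ be the set of indices $i$ such that $V$ is not reversible for $\f s_i$. Then $p_T|_\Lambda$ is injective with discrete image.
\end{theo}
\proof Let $B\subset T$ be the largest subset for which $p_B(\Lambda)$ is discrete. We show that $p_B|_\Lambda$ is injective. Assume that its kernel is non-trivial. Intersect the kernel with the Lie identity component of its Zariski closure, and let $\Delta$ be the commutator subgroup of this intersection. Then $\Delta$ is normal in $\Lambda$, and $p(\Delta)$ is Zariski dense in $S_I$ for a non-empty set $I$ disjoint from $B$.

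The identity component $G'$ of the Zariski closure of $\Delta$ is normal in $G$, and its radical is unipotent. The orbit $G'o$ is a model for $G'$ whose module is a submodule of $V$. Put $D=I\cap T$. If $p_D(\Delta)$ were dense, then $D\ne I$ because $p(\Delta)$ is discrete, and Proposition~\ref{Pnp} would contradict properness. This includes the case $D=\emptyset$.

So $p_D(\Delta)$ is not dense. The Lie algebra of its closure is an ideal. Hence $p_{B'}(\Delta)$ is discrete for some non-empty $B'\subset D$. A discrete Zariski dense subgroup of $S_{B'}$ has discrete normaliser, so $p_{B'}(\Lambda)$ is discrete. This gives $B'\subset B$, a contradiction. \qed

\section{Compact quotients}
\subsection{The group $G_2$}
One case escapes the dimension count. It is the subject of \cite[Problem 2]{AMS5}.

\begin{pr}\label{PG2}
Let $S\subset{\rm GL}(7,\R)$ be the split group $G_2$. Let $\Lambda\subset\R^7\rtimes S$ be torsion-free and map injectively onto a discrete Zariski dense subgroup of $S$. Then $\Lambda$ is not crystallographic.
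\end{pr}
\proof Assume that it is. We identify $\Lambda$ with its linear part where convenient. Let $\alpha$ and $\beta$ be the short and the long simple root. The highest weight of $\R^7$ is $\omega=2\alpha+\beta$, and the positive weights add up to $2\omega$. The positive roots add up to $2\rho=10\alpha+6\beta$.

Step 1: We have $\#\{\gamma\in\Lambda\mid\omega(\mu(\gamma))\le t\}=O(t^2e^{2t})$.

We form products in general position, as in \cite{AMS1,Q}. Apply Section~\ref{S3} to $S$ with $S_D=1$. By Lemma~\ref{LexS}, we may assume that there is an admissible sequence $b_k$. Fix a small $\eps$. Every sequence in $\Lambda$ has a subsequence $\gamma_j$ such that $f\gamma_jf'\in\Omega$ for suitable $f,f'\in\Lambda$, with bounded outer components and $a(f\gamma_jf')=\mu(\gamma_j)+O(1)$. To see this, use the Cartan decomposition and choose first $f$ and then $f'$. By (\ref{prod}), all $b_kf\gamma_jf'b_k$ lie in $\Omega_\eps$ for one large $k$. Hence there is a finite set $F\subset\Lambda$ such that $F\gamma F$ meets $\Omega_\eps$ for every $\gamma\in\Lambda$. It therefore suffices to prove $\#B\le Ce^{2\omega(a)}$ for
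\[B=\{\gamma\in\Lambda\cap\Omega_\eps\mid\|a(\gamma)-a\|\le1\},\qquad a\in\f a^+.\]
Below, $C$ is independent of $a$, whereas $C_B$ may depend on $B$.

Let $x$ be a product of $k$ elements of $B$. By Lemma~\ref{Lprod}\,(iv), its first letter lies in the left translate by $n^-(x)e^a$ of a fixed compact set. Since $\Lambda$ is discrete, $x$ determines this letter up to $C$ possibilities. So there are at least $(\#B/C)^k$ distinct products.

By Lemmas~\ref{Lprod}\,(iv) and \ref{Ldiag}, the affine map $x$ equals $c\,u\,me^{a'}c'$. Here $c,c'$ lie in a compact set depending only on $B$, the map $u$ is a translation of length at most $C_Bk$, $m\in M$, and $\|a'-ka\|\le Ck$. The unit ball meets its image under $me^{a'}$ in a set of volume at least $C^{-k}e^{-2k\omega(a)}$. Hence there is a ball $K$, independent of $k$, such that $xK$ meets the ball of radius $C_Bk$ about $0$ in at least this volume. By properness, the sets $xK$ have bounded overlap. Thus
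\[(\#B/C)^k\,C^{-k}e^{-2k\omega(a)}\le C_Bk^7.\]
Taking $k$-th roots and letting $k\to\infty$ proves the claim.

Step 2: The locally symmetric space $N=\Lambda\backslash X$ has at least two ends.

The orientable $8$-manifold $N$ is homotopy equivalent to the closed orientable $7$-manifold $N'=\Lambda\backslash\R^7$. Let $c\in H^1_c(N;\R)$ be dual to $[N']$, and let $\chi$ be its image in $H^1(N;\R)$. Then $\chi\cap[N']$ is dual to $c\cup c=0$. Poincar\'e duality for $N'$ gives $\chi=0$. So $H_c^1(N;\R)\to H^1(N;\R)$ is not injective, which proves the claim.

Step 3: There is an unbounded open set $\mathcal E\subset\Lambda\backslash S$ of finite volume and with compact boundary whose complement has positive volume.

The use of property (T) to control ends goes back to Corlette \cite{Co}. By Step 2, a compact hypersurface divides $\Lambda\backslash S$ into two unbounded open sets. Let $\varphi$ be the indicator function of one of them. Then $g\mapsto g\varphi-\varphi$ is a continuous cocycle with values in $L^2(\Lambda\backslash S)$. By Proposition~\ref{Pquoted}\,(c), $\varphi$ differs from a constant by an $L^2$-function. Thus one of the two sets has finite volume.

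Step 4: Final contradiction.

Fix a regular $a\in\f a^+$. There is a compact neighbourhood $K$ of $1\in S$ such that every trajectory $\Lambda xe^{ta}$, $t\ge0$, that leaves $\mathcal E$ meets $\Lambda K$ at an integer time $t\geq0$. Choose $x_0$ with $\Lambda x_0K\subset\mathcal E$ so far out that, for $x\in x_0K$, this can only happen for $t\ge t_0$.

For each $\gamma$ and $t$, the set $x_0K\cap\gamma Ke^{-ta}$ has volume $O(e^{-2t\rho(a)})$. If it is non-empty for both $\gamma$ and $\gamma'$, then $\omega(\mu(\gamma^{-1}\gamma'))\le2t\omega(a)+O(1)$. By Step 1, the points of $x_0K$ whose trajectory leaves $\mathcal E$ have volume at most
\[C\sum_{t\ge t_0}t^2e^{t(4\omega-2\rho)(a)},\]
where $C$ is independent of $x_0$. Since $4\omega-2\rho=-2\alpha-2\beta$, this is less than the volume of $K$ for large $t_0$. Hence the set of points whose forward trajectory stays in $\mathcal E$ has positive finite volume. It is forward invariant, so it is invariant up to null sets. By Proposition~\ref{Pquoted}\,(d) it is conull, which contradicts Step 3. \qed

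\subsection{Proof of Theorem~\ref{Tmain}}
Assume that $\Gamma$ is not virtually polycyclic. Let $G$, $\Lambda$ and $Y\cong V$ be as in Proposition~\ref{Pred}, and put $n=\dim Y>0$. By Theorem~\ref{Temb}, $\Lambda$ acts properly on the product of the symmetric spaces $X_i$ of the factors $S_i$, $i\in T$. Together with Lemma~\ref{Lshare}, this gives
\begin{equation}\label{count}
\sum_{i\in T}d_i\le n\le\sum_{i\in T}\dim X_i.
\end{equation}
In particular, $T\ne\emptyset$. By Lemma~\ref{Lsmall}, we have $d_i>\dim X_i$ for all $i\in T$, with the possible exception of one factor of type $G_2$. For this factor, $(d_i,\dim X_i)$ is then $(7,8)$ or $(14,14)$. By (\ref{count}), the exception must occur, and only two cases remain.

Suppose first that $n=\sum_{i\in T}\dim X_i$. Then $p_T(\Lambda)$ is a cocompact lattice in $S_T$. It contains an irreducible lattice of a product of factors that includes the one of type $G_2$. By Proposition~\ref{Pquoted}\,(e), the corresponding infinite subgroup of $\Lambda$ has reductive Zariski closure. So it fixes a point of $Y$, which contradicts properness.

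Otherwise $T$ consists only of a split $G_2$, and $n=7$. Then $V$ is irreducible. Since $\f u$ is nilpotent, $\f u'+[\f u,\f u]\ne\f u$, and therefore $[\f u,\f u]\subset\f u'$. Thus $U$ acts on $Y$ by translations. By Schur's lemma, $R$ acts through $G_2\times\R_{>0}$. As $\Lambda$ acts freely, all its linear parts have the eigenvalue $1$. This condition is Zariski closed, so $R$ acts through $G_2$. Now Proposition~\ref{PG2} gives a contradiction. \qed

\appendix
\section{Removing the solvable part}
We use the following fact on cohomological dimension. If the fundamental group of a closed aspherical $n$-manifold acts properly on a contractible $m$-manifold, then $n\le m$. Equality holds exactly if the action is cocompact. The next reduction is due in essence to \cite{FG,GM,To}. It plays the part that syndetic hulls play in \cite{KL}.

\begin{pr}\label{Pred}
Let $\Gamma$ act properly discontinuously and cocompactly on $\mathbf G/\mathbf H$ as in Theorem~\ref{Tmain}, and suppose that it is not virtually polycyclic. Then there are a group $G$, a model $Y$ of positive dimension and a torsion-free Zariski dense subgroup $\Lambda\subset G$ acting properly discontinuously and cocompactly on $Y$ such that $p|_\Lambda$ is injective with discrete image. The non-compact simple factors of $G$ are those of the Levi factor of $\Gamma$.
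\end{pr}
\proof We pass freely to subgroups of finite index. Since $\Gamma$ is finitely generated, we may assume by Selberg's lemma that it is torsion-free. We may also assume that it lies in the identity component $G_1=U\rtimes R$ of its Zariski closure. The group $R$ fixes a point $o$ of the contractible manifold $\mathbf G/\mathbf H$. The orbit $G_1o=Uo$ is closed, contractible and $\Gamma$-invariant. By the fact above, it is the whole space.

By a theorem of Auslander \cite[Theorem 8.24]{Ra}, the closure of the image of $\Gamma$ in the adjoint semisimple quotient of $G_1$ has solvable identity component. This component is normal by Zariski density, so the image is discrete. We may assume that it is torsion-free. Then $p(\Gamma)$ is discrete and torsion-free. The kernel $\Gamma_0$ of $p|_\Gamma$ is a discrete solvable linear group, hence polycyclic.

Let $J$ be the Zariski closure of $\Gamma_0$ in $G_1$. It is normal, so its orbits are those of $J\cap U$. By \cite[Lemma 4.36]{Ra}, $\dim(J\cap U)$ is at most the Hirsch length of $\Gamma_0$. Hence $\Gamma_0$ acts cocompactly on each $J$-orbit. Put $G=G_1/J$ and $\Lambda=\Gamma/\Gamma_0$, and let $Y$ be the space of $J$-orbits, which is a model. The submersion $\Gamma_0\backslash\mathbf G/\mathbf H\to Y$ has compact connected fibres, so it is proper. Thus $\Lambda$ acts properly and cocompactly on $Y$. Since $\Lambda$ is infinite, $\dim Y>0$. \qed

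\section{Quoted results}
\begin{pr}\label{Pquoted}
\begin{enumerate}[label=(\alph*)]
\item {\rm\cite{Be}} The Jordan projections of the loxodromic elements of a Zariski dense subgroup of a connected linear semisimple group span the Cartan subspace.
\item {\rm\cite{Kr}} If a subset $\cD$ generates the Lie algebra of a Lie group, then the semigroup generated by the elements $\exp t\eta$, $t>0$, $\eta\in\cD$, has non-empty interior.
\item {\rm\cite{BHV}} A connected linear simple group of real rank at least two has property (T). In particular, every continuous $1$-cocycle with values in a unitary representation is a coboundary.
\item {\rm(Mautner--Moore, see \cite{Z})} In a unitary representation of a connected linear simple group, a vector fixed by an unbounded subgroup is fixed by the whole group.
\item {\rm\cite[Chapter IX, Section 6]{Ma2}} Let $\Lambda$ be an irreducible lattice in a connected adjoint semisimple group without compact factors and of real rank at least two. Then the image of $\Lambda$ under any finite-dimensional real representation has semisimple Zariski closure.
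\end{enumerate}
\end{pr}

\begin{thebibliography}{AMS5}
\bibitem[AMS1]{AMS1} H. Abels, G. Margulis, G. Soifer, Semigroups containing proximal linear maps. Israel J. Math. 91 (1995).
\bibitem[AMS2]{AMS2} H. Abels, G. Margulis, G. Soifer, On the Zariski closure of the linear part of a properly discontinuous group of affine transformations. J. Differential Geom. 60 (2002).
\bibitem[AMS3]{AMS3} H. Abels, G. Margulis, G. Soifer, The Auslander conjecture for groups leaving a form of signature $(n-2,2)$ invariant. Israel J. Math. 148 (2005).
\bibitem[AMS4]{AMS4} H. Abels, G. Margulis, G. Soifer, The linear part of an affine group acting properly discontinuously and leaving a quadratic form invariant. Geom. Dedicata 153 (2011).
\bibitem[AMS5]{AMS5} H. Abels, G. Margulis, G. Soifer, The Auslander conjecture for dimension less than 7. arXiv:2011.12788.
\bibitem[Au]{Au} L. Auslander, The structure of complete locally affine manifolds. Topology 3 (1964).
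\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette, Kazhdan's property (T). Cambridge University Press, 2008.
\bibitem[Be]{Be} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires. Geom. Funct. Anal. 7 (1997).
\bibitem[BDD]{BDD} D. Burde, K. Dekimpe, S. Deschamps, The Auslander conjecture for NIL-affine crystallographic groups. arXiv:math/0409476.
\bibitem[Co]{Co} K. Corlette, Hausdorff dimensions of limit sets I. Invent. Math. 102 (1990).
\bibitem[DP]{DP} K. Dekimpe, N. Petrosyan, Crystallographic actions on contractible algebraic manifolds. arXiv:1007.2749.
\bibitem[FG]{FG} D. Fried, W. Goldman, Three-dimensional affine crystallographic groups. Adv. Math. 47 (1983).
\bibitem[GK]{GK} W. Goldman, Y. Kamishima, The fundamental group of a compact flat Lorentz space form is virtually polycyclic. J. Differential Geom. 19 (1984).
\bibitem[GoM]{GoM} I. Goldsheid, G. Margulis, Lyapunov indices of a product of random matrices. Russian Math. Surveys 44 (1989).
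\bibitem[GM]{GM} F. Grunewald, G. Margulis, Transitive and quasitransitive actions of affine groups preserving a generalized Lorentz structure. J. Geom. Phys. 5 (1988).
\bibitem[KL]{KL} I. Kath, M. Lyko, Pseudo-Riemannian symmetric spaces of signature $(2,2)$. arXiv preprint, 2024.
\bibitem[Kr]{Kr} A. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems. SIAM J. Control 12 (1974).
\bibitem[Ma1]{Ma1} G. Margulis, Free completely discontinuous groups of affine transformations. Dokl. Akad. Nauk SSSR 272 (1983).
\bibitem[Ma2]{Ma2} G. Margulis, Discrete subgroups of semisimple Lie groups. Springer, 1991.
\bibitem[Q]{Q} J.-F. Quint, Divergence exponentielle des sous-groupes discrets en rang sup\'erieur. Comment. Math. Helv. 77 (2002).
\bibitem[Ra]{Ra} M. S. Raghunathan, Discrete subgroups of Lie groups. Springer, 1972.
\bibitem[Sm1]{Sm1} I. Smilga, Construction of Milnorian representations. Geom. Dedicata 206 (2020).
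\bibitem[Sm2]{Sm2} I. Smilga, Proper affine actions: a sufficient criterion. Math. Ann. 382 (2022).
\bibitem[So]{So} G. Soifer, Affine crystallographic groups. Amer. Math. Soc. Transl. (2) 163 (1995).
\bibitem[Su]{Su} H. Sussmann, A general theorem on local controllability. SIAM J. Control Optim. 25 (1987).
\bibitem[To]{To} G. Tomanov, Properly discontinuous group actions on affine homogeneous spaces. arXiv:1507.08179.
\bibitem[Z]{Z} R. Zimmer, Ergodic theory and semisimple groups. Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
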